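\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}

\title[Complete Positively Curved Metrics]{Deformations of Complete Metrics\\ of Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of complete metrics of positive sectional curvature on $\R^n$ is contractible, for every $n\geq2$, in a topology which makes the asymptotic cone continuous. This answers the intrinsic form of a question of Rosenberg, which Ghomi settled for hypersurfaces. The contraction shrinks the ideal boundary of each metric by homotheties, so the asymptotic volume ratio evolves continuously and monotonically. It applies as well to nonnegatively curved metrics with Euclidean volume growth. We also show that the positively curved metrics with convex boundary on the $n$-ball form a space with the weak homotopy type of $\Diff(\B^n)/O(n)$, which is not contractible in general.
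\end{abstract}

\maketitle

\section{Introduction}

Any complete metric $g$ of nonnegative curvature on $\R^n$ may be flattened by magnifying it at the origin, that is, by setting
\begin{equation}\label{eq:zoom}
g^s_{ij}(x):=g_{ij}(sx)
\end{equation}
and letting $s\to0$. This deformation has two defects. It does not stay among positively curved metrics, and it is discontinuous at infinity: when $n=2$, the total curvature of $g^s$ is constant for $s>0$ and then drops to zero. Ghomi \cite{ghomi} overcame the analogous difficulties for convex hypersurfaces of $\R^{n+1}$. Answering a question of Rosenberg, he showed that the complete noncompact hypersurfaces of positive curvature form a contractible space, modulo rotations, in a topology which keeps track of their recession cones. His deformations are Minkowski sums, and so they depend on the ambient space. For $n\geq3$, however, very few metrics are induced on hypersurfaces, even locally. Here we solve the problem for all metrics.

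Let $\M^n_+$ be the space of smooth complete metrics of positive sectional curvature on $\R^n$, where $n\geq2$ throughout. By a theorem of Gromoll and Meyer \cite{gm}, it contains every complete noncompact positively curved $n$-manifold up to isometry. We also consider the larger space $\M^n$ of complete metrics of nonnegative sectional curvature which admit a smooth function with positive definite Hessian. Besides $\M^n_+$, it contains all complete nonnegatively curved metrics with Euclidean volume growth (Lemmas \ref{lem:gw} and \ref{lem:euclidean}).

The role of the recession cone is played by the asymptotic cone of $g$. This is the Euclidean cone over a compact metric space $X(g)$, the \emph{ideal boundary}. We say that $g_i\to g$ in the \emph{asymptotic topology} if $g_i\to g$ smoothly on compact sets and $X(g_i)\to X(g)$ in the Gromov--Hausdorff sense. Then the \emph{asymptotic volume ratio}
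$$
\nu(g):=\lim_{R\to\infty}\frac{\vol_g B_g(R)}{R^n\vol\B^n}
$$
is continuous. Here $B_g(R)$ is the closed $g$-ball of radius $R$ about the origin, and $\B^n$ is the Euclidean unit ball. When $n=2$, the total curvature of $g$ is $2\pi(1-\nu(g))$.

\begin{thm}\label{thm:main}
$\M^n_+$ and $\M^n$ are contractible in the asymptotic topology. More precisely, there is a continuous map $\M^n\times[0,1]\to\M^n$, $(g,t)\mapsto g_t$, with the following properties:
\begin{enumerate}
\item $g_0=g$, and $g_1$ is the metric of the paraboloid $x_{n+1}=|x|^2$.
\item $g_t$ has positive sectional curvature for $t>0$. If the curvature operator (resp.\ complex sectional curvature) of $g$ is nonnegative, then that of $g_t$ is positive for $t>0$.
\item $X(g_t)$ is isometric to $\lambda(t)X(g)$, and $\nu(g_t)=\lambda(t)^{n-1}\nu(g)$, where $\lambda\colon[0,1]\to[0,1]$ is a continuous nonincreasing function independent of $g$.
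\end{enumerate}
\end{thm}

By $\lambda X$ we mean $X$ with all distances multiplied by $\lambda$; this is a point when $\lambda=0$. It follows that the subspaces of $\M^n_+$ defined by positivity of the curvature operator, or by an upper bound $\nu\leq\nu_0$, are contractible too. Since $\M^n$ contains the Euclidean metric, its elements may also be flattened, all at once, with no jump in their asymptotic cones.

One might expect the same answer in the compact case, where convex bodies are the easier ones to deform. Intrinsically the opposite is true. Let $\D^n$ be the space of metrics on $\B^n$ with positive sectional curvature whose boundary has positive principal curvatures, in the $C^\infty$ topology. The diffeomorphism group $\Diff(\B^n)$ acts on $\D^n$, and $O(n)$ fixes the metric $P\in\D^n$ of the paraboloid over $\B^n$.

\begin{thm}\label{thm:ball}
The orbit map $\Diff(\B^n)/O(n)\to\D^n$, $[\phi]\mapsto\phi_*P$, is a weak homotopy equivalence.
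\end{thm}

The space $\Diff(\B^n)/O(n)$ has the homotopy type of the pseudoisotopy space of $\S^{n-1}$ \cite{cerf}. So $\D^n$ is weakly contractible for $n=2,3$ \cite{smale,hatcher} and connected for $n\geq6$ \cite{cerf}. It has nontrivial rational homotopy groups for $n=4$ \cite{watanabe} and for all large $n$ \cite{fh,igusa}.

If no control at infinity is asked for, then convexity is not needed, and much weaker curvature conditions may be treated. By a \emph{curvature condition} we mean an open $O(n)$-invariant cone $\C$ of algebraic curvature operators which contains the positive operators and is preserved by adding nonnegative ones. Positive sectional, Ricci, scalar, and isotropic curvature are examples.

\begin{thm}\label{thm:soft}
For every curvature condition $\C$, the space of complete metrics on $\R^n$ which satisfy $\C$ is contractible in the topology of smooth convergence on compact sets.
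\end{thm}

The main step in proving Theorem \ref{thm:main} is to choose a strongly convex function $h_g$, asymptotic to the distance from the origin, which depends continuously on $g$ (Section \ref{sec:exhaustion}). No such choice exists if metrics are only required to converge on compact sets (Note \ref{note:jump}). The asymptotic topology is what makes it possible, because it forces the rays of nearby metrics to be uniformly dense at large scales. We then replace $g$ by metrics induced on graphs of convex functions of $h_g$. These have positive curvature, and their ideal boundaries can be computed exactly (Section \ref{sec:graphs}). Once the ideal boundary has shrunk to a point, the magnification \eqref{eq:zoom}, combined with a vertical stretching of the graph, converges to a paraboloid with no further change at infinity (Section \ref{sec:proofs}).

The positively curved metrics on $\S^3$ form a contractible space \cite{hamilton,hatcher}; see also \cite{bk}. On $\S^n$, $n\geq6$, they do not \cite{css}. For open manifolds, Belegradek and Hu \cite{bh} showed that the complete nonnegatively curved metrics on $\R^2$ form a space homeomorphic to $\ell^2$ under smooth convergence on compact sets; see also \cite{bb}. Their method rests on conformal coordinates. In higher dimensions the results known to us produce nontrivial topology from the soul \cite{bks,bfk}. Ach\'e, Maximo, and Wu \cite{amw} used Ricci flow to show that the moduli space of metrics with nonnegative Ricci curvature and convex boundary on $\B^3$ is connected. We know of no earlier determination of the homotopy type of $\M^n_+$ for $n\geq3$, or of $\D^n$ for $n\geq4$.

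Several of our tools are borrowed. The asymptotic topology, and the plan of first narrowing the cone at infinity and then passing to a paraboloid, are modeled on \cite{ghomi}, though we use none of its results. Convex hypersurfaces of $M\times\R$ were used to improve a single metric on $M$ by Kronwith \cite{kronwith}, Guijarro \cite{guijarro}, and Cabezas-Rivas and Wilking \cite{crw}. The smoothing of convex functions is due to Greene and Wu \cite{gw1,gw2}.

\begin{note}
Theorem \ref{thm:main} does not cover every nonnegatively curved metric on $\R^n$. Those with a closed geodesic, for instance, are not in $\M^n$, and we do not know whether the full space is asymptotically connected. Nor do we decide whether the subspace $\{\nu>0\}$ is contractible in itself, since our deformation leaves it.
\end{note}

\section{Preliminaries: Convexity and Geometry at Infinity}\label{sec:prelim}

\subsection{Notation and convex functions}
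The origin of $\R^n$ is $o$, the distance function of a metric $g$ is $d_g$, and $r=r_g:=d_g(o,\cdot)$. Geodesics have unit speed unless stated otherwise, and a \emph{ray} is a minimizing geodesic defined on $[0,\infty)$. We write $df^2$ for $df\otimes df$. Spaces of smooth functions carry the topology of smooth convergence on compact sets. If complete metrics $g_i$ converge to a complete metric $g$ on compact sets, then $d_{g_i}\to d_g$ uniformly on compact sets, and for each $R$ the balls $B_{g_i}(R)$ lie in a fixed compact set.

A continuous function $f$ on a Riemannian manifold is \emph{strongly convex} if for each compact set $K$ there is $\kappa>0$ such that $f(c(s))-\kappa s^2$ is convex for all geodesics $c$ in $K$. For smooth $f$ this means that $\Hess f>0$. For continuous $f$ it is enough that $f\circ c$ have, at each point, a smooth lower support function with second derivative at least $2\kappa$.

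\begin{lem}[Greene--Wu \cite{gw1,gw2}]\label{lem:gw}
Every strongly convex function on a Riemannian manifold is a uniform limit of smooth strongly convex functions. Every complete noncompact manifold of positive sectional curvature admits a smooth strongly convex function.\qed
\end{lem}

We glue convex functions by the \emph{regularized maximum} \cite[Lemma I.5.18]{demailly},
$$
\rmax(t_1,\dots,t_k):=\int_{\R^k}\max_i(t_i+s_i)\prod_i\vartheta(s_i)\,ds,
$$
where $\vartheta\geq0$ is smooth, even, supported in $[-1/2,1/2]$, and has integral $1$. This function is smooth and convex, and its partial derivatives are nonnegative and add up to $1$. Hence the regularized maximum of smooth strongly convex functions is again such a function. Further, $\max\leq\rmax\leq\max+1/2$, and $t_i$ may be omitted from the list whenever $t_i+1\leq t_j$ for some $j$.

\subsection{The ideal boundary}\label{subsec:ideal}
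Let $g$ be a complete metric of nonnegative sectional curvature on $\R^n$. If $\gamma$, $\sigma$ are minimizing geodesics from $o$, then by Toponogov's theorem
\begin{equation}\label{eq:mono}
t\longmapsto d_g(\gamma(t),\sigma(t))/t\quad\text{is nonincreasing.}
\end{equation}
For rays we denote the limit by $\ell(\gamma,\sigma)$, and define the angle $\angle(\gamma,\sigma)\in[0,\pi]$ by $\ell=2\sin(\angle/2)$. The ideal boundary $X(g)$ is the set of rays from $o$, with rays at angle zero identified, and with the metric $\angle$.

We use the following standard facts \cite{kasue,gk}, \cite[Chap.~10]{bbi}. The space $X(g)$ is compact. As $\lambda\to0$, the pointed spaces $(\R^n,\lambda d_g,o)$ converge in the Gromov--Hausdorff sense to the Euclidean cone over $X(g)$. Hence, up to isometry, $X(g)$ does not depend on the base point and is unchanged by rescaling $g$. Finally, Hausdorff measure is continuous under a lower curvature bound \cite[Thm.~10.8]{bgp}. So $\nu(g)$ depends continuously on $X(g)$, and
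\begin{equation}\label{eq:avr}
\nu(g)=\mathcal H^{n-1}(X(g))/\mathcal H^{n-1}(\S^{n-1}).
\end{equation}

\begin{lem}\label{lem:geodesic}
Any two points of $X(g)$ are joined by a minimizing geodesic in $X(g)$.
\end{lem}
\begin{proof}
The cone over $X(g)$ is a limit of proper geodesic spaces, so it is a geodesic space. If $\angle(\gamma,\sigma)<\pi$, a segment between the corresponding half-lines of the cone misses the vertex and projects to a segment in $X(g)$. If $\angle(\gamma,\sigma)=\pi$, then $\gamma\cup\sigma$ is a line by \eqref{eq:mono}, and $(\R^n,g)$ splits isometrically as $\R\times N$. The manifold $N$ is contractible and has positive dimension, so it is not compact. A ray in $N$ makes the angle $\pi/2$ with both $\gamma$ and $\sigma$, and the first case applies.
\end{proof}

\subsection{Continuous bounds}\label{subsec:bounds}
From now on $\M^n$ carries the asymptotic topology. It is metrizable, since we may add the Gromov--Hausdorff distance of ideal boundaries to a metric for smooth convergence on compact sets. So it admits partitions of unity. In particular, a function on $\M^n$ which is locally bounded above is dominated by a continuous function.

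\section{A Continuous Family of Convex Exhaustions}\label{sec:exhaustion}

The main result of this section is:

\begin{prop}\label{prop:h}
There is a continuous map $\M^n\to C^\infty(\R^n)$, $g\mapsto h_g$, such that
$$
\Hess_gh_g>0,\qquad \min h_g=1,\qquad\text{and}\qquad \lim_{x\to\infty}h_g(x)/r_g(x)=1.
$$
The minimum point $p(g)$ of $h_g$ depends continuously on $g$.
\end{prop}

The natural candidate for $h_g$ is the Busemann function of $g$. It is neither smooth nor evidently continuous in $g$. We show instead that its growth is locally uniform in $g$ (Section \ref{subsec:rays}), and then glue together approximations of its multiples (Section \ref{subsec:gluing}).

\subsection{Uniform density of rays}\label{subsec:rays}
The next lemma is the only place in this section where convergence of the ideal boundaries is used.

\begin{lem}\label{lem:rays}
Let $g_i\to g$ in $\M^n$, let $x_i$ be points with $\rho_i:=r_{g_i}(x_i)\to\infty$, and let $\e>0$. Then for all large $i$ there is a $g_i$-ray $\gamma$ from $o$ with $d_{g_i}(x_i,\gamma(\rho_i))\leq\e\rho_i$.
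\end{lem}
\begin{proof}
Suppose that this fails along a subsequence. Let $N(\delta)$ be the largest number of points of $X(g)$ whose mutual $\ell$-distances are at least $\delta$. This is a finite, monotone, integer valued function of $\delta>0$. So there are $0<\delta<\delta'<\e$ with $N(\delta)=N(\delta')=:N$.

Since $X(g_i)\to X(g)$, for large $i$ there are $g_i$-rays $\gamma_i^1,\dots,\gamma_i^N$ from $o$ with mutual $\ell$-distances at least $\delta$. Let $\gamma_i^0$ be a minimizing $g_i$-geodesic from $o$ to $x_i$. By assumption $d_{g_i}(\gamma_i^0(\rho_i),\gamma_i^k(\rho_i))>\e\rho_i$ for $1\leq k\leq N$. So \eqref{eq:mono} gives
$$
d_{g_i}\big(\gamma_i^j(t),\gamma_i^k(t)\big)\geq\delta t\qquad\text{for } 0\leq j<k\leq N\text{ and } t\leq\rho_i.
$$
After passing to a further subsequence, these $N+1$ geodesics converge to rays of $g$ which satisfy the same inequalities for all $t$. Thus $N(\delta)\geq N+1$, a contradiction.
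\end{proof}

For a ray $\gamma$ set $b_\gamma(x):=\lim_{t\to\infty}(t-d_g(x,\gamma(t)))$, and let $b_g$ be the supremum of $b_\gamma$ over all rays from $o$. These functions are convex \cite{cg} and $1$-Lipschitz, and $|b_g|\leq r_g$.

\begin{lem}\label{lem:busemann}
For each $\theta\in(0,1)$, the function $g\mapsto\sup_{\R^n}(\theta r_g-b_g)$ is finite and locally bounded on $\M^n$.
\end{lem}
\begin{proof}
Otherwise there is a convergent, possibly constant, sequence $g_i\to g$, and there are points $x_i$, with $\theta\rho_i-b_{g_i}(x_i)\to\infty$, where $\rho_i:=r_{g_i}(x_i)$. Then $\rho_i\to\infty$. For large $i$, the ray given by Lemma \ref{lem:rays} with $\e=1-\theta$ satisfies
$$
b_{g_i}(x_i)\geq b_\gamma(x_i)\geq\rho_i-d_{g_i}(x_i,\gamma(\rho_i))\geq\theta\rho_i,
$$
which is a contradiction.
\end{proof}

\subsection{Gluing}\label{subsec:gluing}
Fix numbers $0<\alpha_1<\beta_1<\alpha_2<\beta_2<\cdots$ which converge to $1$. By Lemma \ref{lem:busemann} and Section \ref{subsec:bounds}, there are continuous functions $C_j\colon\M^n\to(0,\infty)$ with
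\begin{equation}\label{eq:Cj}
\alpha_jr_g-C_j(g)+1\leq\beta_jb_g\leq\beta_jr_g\qquad\text{on }\R^n.
\end{equation}
Choose continuous functions $R_1<R_2<\cdots$ on $\M^n$ such that $R_j\geq j+1$ and
\begin{equation}\label{eq:Rj}
(\alpha_{j+1}-\beta_j)(R_j-1)\geq C_{j+1}+4.
\end{equation}

\begin{lem}\label{lem:uj}
For each $j$ there is a continuous map $\M^n\to C^\infty(\R^n)$, $g\mapsto u_j$, such that on $B_g(R_j(g))$ we have
\begin{equation}\label{eq:uj}
\Hess_gu_j>0\qquad\text{and}\qquad\alpha_jr_g-C_j(g)<u_j<\beta_jr_g+1.
\end{equation}
\end{lem}
\begin{proof}
Fix $g'\in\M^n$ and a smooth strongly convex function $\psi$ for $g'$. For $\eta>0$ the function $\beta_jb_{g'}+\eta\psi$ is strongly convex. Taking $\eta$ small and applying Lemma \ref{lem:gw}, we obtain a smooth strongly convex function $u$ with $|u-\beta_jb_{g'}|<1$ on the compact set $K:=B_{g'}(R_j(g')+1)$. By \eqref{eq:Cj}, $u$ satisfies \eqref{eq:uj} on $K$ when $g=g'$. The inequalities are strict, so they persist on $K$ for $g$ near $g'$. For such $g$ we also have $B_g(R_j(g))\subset K$. Thus a single function $u$ serves a whole neighborhood of $g'$. Since the conditions \eqref{eq:uj} are convex in $u_j$, a partition of unity on $\M^n$ completes the proof.
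\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:h}]
Set $v_j:=u_j-j$ and $L_j:=\alpha_jr-C_j-j$. Call the index $j$ \emph{active} at $x$ if $r(x)\leq R_j$. Where $j$ is active,
\begin{equation}\label{eq:vj}
L_j<v_j<\beta_jr+1-j.
\end{equation}
From \eqref{eq:Rj} and \eqref{eq:vj} we obtain
\begin{align}
v_{j+1}&>v_j+2 &&\text{where } R_j-1\leq r\leq R_j,\label{eq:drop}\\
L_{j+1}&>L_j &&\text{where } r\geq R_j.\label{eq:lines}
\end{align}
Let $k$ be the first active index at $x$. Then $v_k(x)>L_k(x)\geq L_j(x)$ for $j\leq k$ by \eqref{eq:lines}, while $v_j(x)>L_j(x)$ for $j\geq k$. So the supremum of the active $v_j(x)$ exceeds every $L_j(x)$. In particular $v_k(x)>-C_1-1$. By \eqref{eq:vj}, each $v_j(x)$ with $j>r(x)+C_1+3$ lies more than $1$ below $v_k(x)$. Consequently
$$
h(x):=\rmax\big(v_k(x),v_{k+1}(x),\dots,v_J(x)\big)
$$
is independent of $J$ once $J$ is large, and a single $J$ serves a neighborhood of $(g,x)$ in $\M^n\times\R^n$.

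Near $(g,x)$, the first active index is constant unless $r(x)=R_k$. In that case it is $k$ or $k+1$, and $v_k$ may be omitted by \eqref{eq:drop}. So near each $(g,x)$, $h$ is the regularized maximum of a fixed finite list of the functions $v_j$, all of which are active. Hence $h$ is smooth, has positive definite Hessian, and depends continuously on $g$. Moreover
$$
\alpha_jr-C_j-j\leq h\leq r+1/2\qquad\text{for all } j,
$$
so $h/r\to1$.

Being proper and strongly convex, $h$ has exactly one critical point $p(g)$, a nondegenerate minimum. Any function sufficiently close to $h$ has a local minimum close to $p(g)$. So $p$ is continuous, and $h_g:=h-h(p(g))+1$ is the desired function.
\end{proof}

\subsection{Euclidean volume growth}
Here we justify a statement made in the introduction. The counting argument is due to Perelman and Kapovitch; see \cite{kapovitch}.

\begin{lem}\label{lem:euclidean}
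If $g$ is a complete metric of nonnegative sectional curvature on $\R^n$ and $\nu(g)>0$, then $g\in\M^n$.
\end{lem}
\begin{proof}
By \eqref{eq:avr}, there is $c>0$ such that for all small $\delta$ we can find at least $c\,\delta^{1-n}$ rays $\gamma_k$ from $o$ with mutual angles $\angle\geq\delta$. On the other hand, a set of unit vectors in $\R^n$ with mutual angles at least $\delta$ has at most $C\delta^{2-n}$ elements within distance $\delta$ of a given hyperplane, where $C=C(n)$. Fix $\delta<c/C$, and put $f:=\sum_k\exp b_{\gamma_k}$.

Given a point $y$, choose $t_i\to\infty$ so that, for each $k$, minimizing geodesics from $y$ to $\gamma_k(t_i)$ converge to a ray $\sigma_k$. Let $w_k:=\sigma_k'(0)$. By Toponogov's theorem, the angle between $w_k$ and $w_l$ is at least $\angle(\gamma_k,\gamma_l)\geq\delta$. So each unit vector $v$ at $y$ satisfies $|g(v,w_k)|\geq\delta$ for some $k$. The function $b_{\gamma_k}(y)+1-d_g(\cdot,\sigma_k(1))$ supports $b_{\gamma_k}$ from below at $y$, and has gradient $w_k$ there. Since $b_{\gamma_k}$ is convex, it follows that
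$$
f(\exp_y sv)\geq\sum_k\exp\big(b_{\gamma_k}(y)+s\,g(v,w_k)\big),
$$
with equality at $s=0$. The second derivative of the right side at $s=0$ is at least $\delta^2e^{-r(y)}$. So $f$ is strongly convex, and Lemma \ref{lem:gw} applies.
\end{proof}

\begin{note}\label{note:jump}
Proposition \ref{prop:h} fails for the topology of smooth convergence on compact sets. Take a two dimensional cone of total angle less than $\pi$, and smooth its tip keeping the curvature nonnegative. By choosing coordinates centered farther and farther from the tip, we obtain isometric metrics $g_i\in\M^2$ which converge to the Euclidean metric on compact sets. Every point far from the tip is the base of a geodesic loop, and so it cannot be a critical point of a strongly convex function. Hence functions which are strongly convex for $g_i$ cannot converge smoothly to a function with a nondegenerate minimum.
\end{note}

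\section{Curvature and Ideal Boundary of Convex Graphs}\label{sec:graphs}

For a smooth function $f$ on a Riemannian manifold $(M,g)$, the metric induced on the graph of $f$ in $M\times\R$ is $G:=g+df^2$. It is complete whenever $g$ is. We now find its curvature and its ideal boundary.

\subsection{Curvature}
For a symmetric bilinear form $S$, let $S\wedge S$ be the induced form on bivectors:
$$
(S\wedge S)(v\wedge w,v'\wedge w'):=S(v,v')S(w,w')-S(v,w')S(w,v').
$$
We regard the curvature tensor $\Rm$ as a form on bivectors too, with the sign which makes it positive on the round sphere.

\begin{lem}\label{lem:gauss}
With $W:=1+|df|_g^2$, we have
$$
\Rm_G=\Rm_g+\frac{\Hess_gf\wedge\Hess_gf}{W},\qquad\text{and}\qquad\Hess_Gf=\frac{\Hess_gf}{W}.
$$
So if $g$ has nonnegative sectional curvature and $\Hess_gf\geq0$ (resp.\ $>0$), then $G$ has nonnegative (resp.\ positive) sectional curvature. The same holds for the curvature operator and the complex sectional curvature.
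\end{lem}
\begin{proof}
The second fundamental form of the graph, with respect to its upward normal, is $W^{-1/2}\Hess_gf$. So the first formula is the Gauss equation. The height function of $M\times\R$ has parallel gradient, whose normal component along the graph is $W^{-1/2}$. This gives the second formula. Finally, $S\wedge S$ is positive (semi)definite when $S$ is, and the three notions of positivity for $\Rm$ make no reference to an inner product.
\end{proof}

\subsection{Linear growth}
In the rest of this section $g$ is a complete metric of nonnegative sectional curvature on $\R^n$.

\begin{prop}\label{prop:linear}
Let $f$ be a smooth convex function on $(\R^n,g)$ with $f/r\to\Lambda\in[0,\infty)$ at infinity, and set $G:=g+df^2$. Then $X(G)$ is isometric to $(1+\Lambda^2)^{-1/2}X(g)$. Furthermore
\begin{equation}\label{eq:diam}
\limsup_{i\to\infty}d_G(x_i,y_i)/\rho_i\leq\pi
\end{equation}
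whenever $\rho_i\to\infty$, $r(x_i)/\rho_i\to1$, and $r(y_i)/\rho_i\to1$.
\end{prop}
\begin{proof}
Put $a:=\sqrt{1+\Lambda^2}$. Let $C$ be the cone over $X(g)$. We write its points as $x=(\xi,t)$, where $\xi\in X(g)$ and $t=|x|$ is the distance from the vertex. The map $(\xi,t)\mapsto(\xi,at)$ identifies $C$, as a set, with the cone over $a^{-1}X(g)$. The metric of the latter cone then becomes
$$
D\big((\xi,t),(\xi',t')\big):=a\sqrt{t^2+t'^2-2tt'\cos\big(\angle(\xi,\xi')/a\big)}.
$$
Let $\Gamma\subset C\times\R$ be the graph of $\Lambda|\cdot|$. The lift to $\Gamma$ of a Lipschitz curve $(\xi(\tau),t(\tau))$ has length
$$
\int\sqrt{a^2\dot t^{\,2}+t^2|\dot\xi|^2}\,d\tau,
$$
which is also the $D$-length of the curve.

Let $\lambda_i\to0$. The spaces $M_i:=(\R^n,\lambda_id_g)$ converge to $C$, and the functions $f_i:=\lambda_if$ converge to $\Lambda|\cdot|$. Note that $\lambda_id_G$ is the intrinsic distance on the graph of $f_i$ in $M_i\times\R$. We claim that if $x_i,y_i\in M_i$ converge to $x,y\in C$, then
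\begin{equation}\label{eq:claim}
\lambda_id_G(x_i,y_i)\longrightarrow D(x,y).
\end{equation}

For the lower bound, take shortest curves from $x_i$ to $y_i$ on the graph of $f_i$. Any subsequence of bounded length has a further subsequence which converges to a curve in $\Gamma$. Length is lower semicontinuous, so $\liminf\lambda_id_G(x_i,y_i)\geq D(x,y)$.

For the upper bound, let $L(x,y)$ be the length of the lift to $\Gamma$ of a segment of $C$ from $x$ to $y$. This does not depend on the choice of the segment, because $|\cdot|$ varies along a segment of a Euclidean cone exactly as it does along the corresponding segment of the plane. Let $\sigma_i\colon[0,1]\to M_i$ be minimizing geodesics of constant speed from $x_i$ to $y_i$. They subconverge to a segment $\sigma$ from $x$ to $y$. The functions $f_i\circ\sigma_i$ are convex and subconverge uniformly to $\Lambda|\sigma|$. The length of the graph of a convex function on an interval is continuous under uniform convergence. Hence
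\begin{equation}\label{eq:L}
\limsup\lambda_id_G(x_i,y_i)\leq L(x,y).
\end{equation}

By Lemma \ref{lem:geodesic}, $x$ and $y$ lie on the sides of a planar sector of angle $\theta\leq\pi$, which is isometrically embedded in $C$ and has the same vertex. The part of $\Gamma$ over this sector is a piece of a circular cone in $\R^3$, which unrolls to a sector of angle $\theta/a$. So it contains a curve from $x$ to $y$ of length $D(x,y)$. The projection of this curve to the sector is either a segment, or a smooth curve which misses the vertex. In both cases it has inscribed polygons $x=z_0,z_1,\dots,z_m=y$ for which $\sum_kL(z_{k-1},z_k)$ is as close to $D(x,y)$ as we wish. Approximating each $z_k$ by points of $M_i$ and applying \eqref{eq:L} to each side proves \eqref{eq:claim}.

Since $d_G\geq d_g$, the convergence \eqref{eq:claim} shows that the asymptotic cone of $G$ is $(C,D)$. Thus $X(G)=a^{-1}X(g)$. Finally, if $|x|=|y|=1$, then $D(x,y)\leq2a\sin(\pi/2a)\leq\pi$, which gives \eqref{eq:diam}.
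\end{proof}

\subsection{Quadratic growth}
Next we show that steeper graphs have a half-line as their asymptotic cone.

\begin{lem}\label{lem:point}
Let $f$ be a smooth convex function on $(\R^n,g)$ with $f\to\infty$ at infinity, and set $G:=g+df^2$. If $\diam_G\{f=T\}=o(T)$ as $T\to\infty$, then $X(G)$ is a point.
\end{lem}
\begin{proof}
Let $\gamma$, $\sigma$ be rays of $G$ from $o$. For large $T$ they meet $\{f=T\}$, at times $t$ and $t'$ say. Since $|df|_G\leq1$, we have $t\geq T-f(o)$. Further, $|t-t'|\leq d_G(\gamma(t),\sigma(t'))=o(T)$. So $d_G(\gamma(t),\sigma(t))=o(t)$, and $\angle(\gamma,\sigma)=0$.
\end{proof}

\begin{prop}\label{prop:quadratic}
Let $h>0$ be a smooth convex function on $(\R^n,g)$ with $h/r\to1$ at infinity. Then the ideal boundary of $g+d(ch^2)^2$ is a point for every $c>0$.
\end{prop}
\begin{proof}
Fix $\Lambda\geq1$, and apply \eqref{eq:diam} to the function $\Lambda h$. If $\rho$ is large, then any two points of $\{h=\rho\}$ are joined by a curve whose length in the metric $g+\Lambda^2dh^2$ is at most $5\rho$. Along this curve $\int|dh|\leq5\rho/\Lambda$, and so $h\leq6\rho$. Hence its length in the metric $g+d(ch^2)^2$ is at most
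$$
5\rho+2c\int h\,|dh|\leq5\rho+60c\rho^2/\Lambda.
$$
As $\Lambda$ is arbitrary, Lemma \ref{lem:point} applies to $f=ch^2$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
Let $h=h_g$ and $p=p(g)$ be given by Proposition \ref{prop:h}. The deformation has three stages, to be traversed in succession.

\smallskip
\emph{Shrinking the ideal boundary.} For $t\in[0,1]$ and $y\geq1$ set
$$
\varphi_t(y):=\frac{2t\,y^2}{1+\sqrt{1+(1-t)^2y^2}},\qquad\text{and}\qquad G_t:=g+d(\varphi_t\circ h)^2.
$$
The function $\varphi_t(y)$ is smooth in $(t,y)$, with $\varphi_0=0$ and $\varphi_1(y)=y^2$. For $0<t<1$ it equals $2t(1-t)^{-2}(\sqrt{1+(1-t)^2y^2}-1)$, so its graph is an arc of a hyperbola with asymptotic slope $2t/(1-t)$. In particular $\varphi_t'>0$ and $\varphi_t''>0$ for all $t>0$. So $\varphi_t\circ h$ is strongly convex, and $G_t$ has positive curvature by Lemma \ref{lem:gauss}. By Proposition \ref{prop:linear} for $t<1$, and Proposition \ref{prop:quadratic} for $t=1$,
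$$
X(G_t)=\frac{1-t}{\sqrt{(1-t)^2+4t^2}}\,X(g).
$$
Since $\diam X(g)\leq\pi$, the right side is continuous in $(g,t)$. As $h$ is continuous in $g$, it follows that $(g,t)\mapsto G_t$ is continuous in the asymptotic topology. This stage ends at $g+df^2$, where $f:=h^2$.

\smallskip
\emph{Magnifying.} For $s\in[0,1]$ let $m_s(x):=p+s(x-p)$, and define
$$
g^s_{ij}:=g_{ij}\circ m_s,\qquad f^s(x):=\int_0^1(1-\tau)\,D^2f\big(m_{\tau s}(x)\big)(x-p,x-p)\,d\tau,
$$
where $D^2$ is the Euclidean Hessian. Both depend continuously on $(g,s)$, with all derivatives, on compact sets. Since $df$ vanishes at $p$, for $s>0$ we have
$$
g^s=s^{-2}m_s^*g\qquad\text{and}\qquad f^s=s^{-2}\big(f\circ m_s-f(p)\big).
$$
Thus $g^s$ is complete and nonnegatively curved, and $f^s$ is strongly convex for $g^s$. This is also true for $s=0$, because $g^0$ has constant coefficients and $f^0$ is a positive definite quadratic form in $x-p$. So
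$$
G^s:=g^s+(df^s)^2
$$
is complete and positively curved for all $s\in[0,1]$, and $G^1=g+df^2$. For $s>0$,
$$
G^s=s^{-2}m_s^*\big(g+d(h^2/s)^2\big),
$$
so $X(G^s)$ is a point by Proposition \ref{prop:quadratic}. The level set $\{f^0=T\}$ is an ellipsoid of intrinsic diameter $O(\sqrt T)$, so $X(G^0)$ is a point too, by Lemma \ref{lem:point}. Hence $G^s$ is continuous in the asymptotic topology, as $s$ decreases from $1$ to $0$.

\smallskip
\emph{Rounding the paraboloid.} The metric $G^0$ is determined by the inner product $g^0$, the positive definite form $\frac12D^2f(p)$, and the point $p$. We move these linearly to the Euclidean inner product, the form $|x|^2$, and the origin. Each resulting metric is that of an elliptic paraboloid. So it has positive curvature operator, and its ideal boundary is a point by Lemma \ref{lem:point}.

\smallskip
This establishes (1). Property (2) follows from Lemma \ref{lem:gauss}, and (3) from the above description of the ideal boundaries together with \eqref{eq:avr}. By (2) and Lemma \ref{lem:gw}, the deformation preserves both $\M^n$ and $\M^n_+$.\qed

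\subsection{Proof of Theorem \ref{thm:ball}}
Let $\F$ be the space of smooth functions $f\colon\B^n\to[0,1]$ such that $f^{-1}(1)=\d\B^n$, and the only critical point of $f$ in $\B^n$ is a nondegenerate minimum with value $0$. Put $f_0(x):=|x|^2$, so that $P=dx^2+df_0^2$. We compare $\D^n$ and $\F$ by means of
$$
\E:=\{(g,f)\in\D^n\times\F\mid\Hess_gf>0\}.
$$

\begin{lem}\label{lem:ED}
The projection $\E\to\D^n$ is a homotopy equivalence.
\end{lem}
\begin{proof}
For $g\in\D^n$, let $V_g$ be the convex set of smooth functions with $\Hess_gf>0$ and $f=1$ on $\d\B^n$. First we check that $V_g$ is not empty. Let $\rho$ be the distance from $\d\B^n$, and let $\kappa\in(0,1)$ be a lower bound for the principal curvatures of $\d\B^n$. Apply the second variation formula to parallel fields along a shortest geodesic to the boundary, as in \cite[Thm.~1.10]{cg}. It shows that at each interior point $\rho$ has a smooth upper support function $\bar\rho$, with $|d\bar\rho|=1$ and $\Hess\bar\rho\leq-\kappa(g-d\bar\rho^2)$ at that point. Hence $e^{-\rho}$ is strongly convex in the interior, and has positive definite Hessian on a collar $\{\rho\leq2\e\}$ where it is smooth.

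By Lemma \ref{lem:gw}, there is a smooth strongly convex function $u$ on the interior which is uniformly close to $(e^{-\rho}+e^{-\e})/2$. Then, for some $\eta>0$, we have $u<e^{-\rho}-\eta$ near $\d\B^n$, and $u>e^{-\rho}+\eta$ near $\{\rho=2\e\}$. The function which equals $\eta\rmax(e^{-\rho}/\eta,u/\eta)$ on the collar, and $u$ elsewhere, belongs to $V_g$.

Each $f\in V_g$ is less than $1$ in the interior. All its critical points are strict local minima, so none lies on the boundary. There is only one, since any two interior points are joined by a geodesic. Thus $\hat f:=(f-\min f)/(1-\min f)$ lies in $\F\cap V_g$. An element of $V_g$ also lies in $V_{g'}$ for $g'$ near $g$. So a partition of unity on $\D^n$, followed by the normalization $f\mapsto\hat f$, gives a section of the projection. Normalized linear interpolation in the fibers deforms $\E$ onto this section.
\end{proof}

The next lemma is well known \cite{cerf}. We include a proof, by Moser's method.

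\begin{lem}\label{lem:F}
The map $\Diff(\B^n)\to\F$, $\phi\mapsto f_0\circ\phi^{-1}$, is a principal bundle whose group deformation retracts onto $O(n)$.
\end{lem}
\begin{proof}
Given $f\in\F$, take a Morse chart at its minimum, and extend it along a gradient-like field which is radial in the chart. This gives $\phi$ with $f\circ\phi=f_0$, so the action is transitive. It remains to find a continuous local section near $f_0$.

Let $f$ be close to $f_0$. After composing with a M\"obius transformation of $\B^n$, which is close to the identity and depends continuously on $f$, we may assume that the minimum of $f$ is at $o$. Put $f_t:=f_0+t(f-f_0)$, and define
$$
H_t(x):=\int_0^1D^2f_t(\tau x)\,d\tau,\qquad w(x):=\int_0^1\nabla(f-f_0)(\tau x)\,d\tau.
$$
Then $H_t$ is positive definite, $\nabla f_t(x)=H_t(x)x$, and $(f-f_0)(x)=\langle w(x),x\rangle$. So the smooth vector field $Y_t:=-H_t^{-1}w$ satisfies $df_t(Y_t)=-(f-f_0)$. In particular it is tangent to $\d\B^n$. Its flow $\phi_t$ depends continuously on $f$ and satisfies $f_t\circ\phi_t=f_0$. So $f\mapsto\phi_1$ is a local section.

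Finally, if $f_0\circ\psi=f_0$, then $\psi_s(x):=\psi(sx)/s$ is a diffeomorphism of $\B^n$ with the same property, and $\psi_s\to d\psi_o\in O(n)$ as $s\to0$.
\end{proof}

The projection $\E\to\F$ is equivariant under $\Diff(\B^n)$. So by Lemma \ref{lem:F} it is a fiber bundle. Its fiber over $f_0$ consists of all positively curved metrics $g$ on $\B^n$ with $\Hess_gf_0>0$, since this inequality already makes the boundary strictly convex. We contract the fiber in three stages:
\begin{itemize}
\item pass from $g$ to $g+df_0^2$ through the metrics $g+t\,df_0^2$;
\item follow $g^s+df_0^2$ as $s\to0$, where $g^s$ is given by \eqref{eq:zoom};
\item move the constant metric $g^0$ linearly to the Euclidean one.
\end{itemize}
Each $g^s$ is nonnegatively curved, and $f_0$ is strongly convex for it. So both conditions which define the fiber are preserved, by Lemma \ref{lem:gauss}. Hence $\E\to\F$ is a weak homotopy equivalence.

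Now consider the map
$$
\Diff(\B^n)/O(n)\to\E,\qquad[\phi]\mapsto(\phi_*P,\,f_0\circ\phi^{-1}).
$$
Its composition with $\E\to\F$ is a weak homotopy equivalence by Lemma \ref{lem:F}. So it is one itself. Its composition with $\E\to\D^n$ is the orbit map, and Lemma \ref{lem:ED} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:soft}}
Here we create a small conical point by a conformal change, and then magnify it. Recall that the curvature operator of $e^{-2u}g$ is $e^{2u}(R_g+\widehat S)$. In this formula $R_g$ is the curvature operator of $g$,
$$
S:=\Hess u+du^2-\tfrac12|du|^2g,
$$
and $\widehat S$ is the operator on bivectors with $\widehat S(e_i\wedge e_j)=(s_i+s_j)\,e_i\wedge e_j$, where $e_i$ are orthonormal eigenvectors of $S$ with eigenvalues $s_i$.

The injectivity radius at $o$ is locally bounded below as a function of $g$. So there is a continuous function $\rho(g)>0$ such that $r^2$ is smooth on $B_g(2\rho)$ and depends continuously on $g$ there. Fix a smooth function $\chi$ which equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. For $\e\in(0,1]$ and $\delta\in[0,1]$ set
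$$
u=u_{\e,\delta}:=\frac\delta2\,\chi(r/\rho)\log q,\qquad q:=\e^2+r^2.
$$
Where $r\geq\rho/2$ we have $S=O(\delta)$. Where $r\leq\rho/2$, the estimate $\Hess(r^2/2)=g+O(r^2)$ gives $S=S_0+O(\delta)$, with
$$
S_0:=\Big(\frac\delta q-\frac{\delta^2r^2}{2q^2}\Big)g-\frac{(2\delta-\delta^2)r^2}{q^2}\,dr^2.
$$
The error terms are uniform in $\e$, and locally uniform in $g$. The eigenvalues of $\widehat S_0$ are $2\delta\e^2/q^2$ and $2\delta/q-\delta^2r^2/q^2$, which are positive for $\delta>0$. Now $\C$ is open and is preserved by adding nonnegative operators, and $u$ is supported in $B_g(\rho)$. Hence there is a continuous function $\delta(g)\in(0,1]$ such that $e^{-2u}g$ satisfies $\C$ for all $\e\in(0,1]$ and all $\delta\leq\delta(g)$. These metrics are complete, since they equal $g$ outside a compact set.

First let $\delta$ increase from $0$ to $\delta(g)$, with $\e=1$. Next fix $\delta=\delta(g)$, and let $\e$ decrease from $1$ to $0$ in the family of metrics with coefficients
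$$
\e^{2\delta}e^{-2u_{\e,\delta}(\e x)}g_{ij}(\e x).
$$
For $\e>0$ these are homothetic to $e^{-2u}g$, so they are complete and satisfy $\C$. Let $a$ be the constant metric $g(o)$. As $\e\to0$, we have $r^2(\e x)/\e^2\to|x|_a^2$ smoothly on compact sets, and locally uniformly in $g$. So the family extends continuously to $\e=0$, where it equals
$$
(1+|x|_a^2)^{-\delta}a.
$$
This metric is complete because $\delta\leq1$. It has positive curvature operator by the above computation, in which the error terms now vanish. Both properties persist as we move $a$ linearly to the Euclidean inner product and increase $\delta$ to $1$. Thus every metric is deformed to $(1+|x|^2)^{-1}dx^2$.\qed

\end{document}
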